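# Varieties of groups and of lattice-ordered groups with the amalgamation property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a variety of groups has the amalgamation property if and only if it is abelian or is the variety of all groups. This answers Problem 6 of Hanna Neumann's *Varieties of Groups* (1967). We also prove that the only non-trivial variety of lattice-ordered groups with the amalgamation property is the abelian one. The second proof, and a previously known case of the first, use Janelidze's idea of a weak representation of actions.

## 1. Introduction

A class 𝒱 of algebras has the *amalgamation property* (AP) if, for any embeddings H → A and H → B in 𝒱, there are D ∈ 𝒱 and embeddings A → D and B → D that agree on H.

### Previous results

**Groups.** The variety of all groups has AP by Schreier's theorem [18]. Every abelian variety has AP: take D = (A × B)/{(h, h⁻¹) : h ∈ H}. Hanna Neumann asked whether any other variety does [14, Problem 6]. See also Kovács and Newman [13, p. 422], and Bergman [2, §1], who records it as a longstanding open question.

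The answer is known to be negative for varieties containing a finite non-abelian group. In fact, Fitzpatrick and Wiegold [6] show that such a variety contains an amalgam over a normal subgroup that embeds in no group satisfying a law. This leaves the non-abelian varieties in which every finite group is abelian. These exist, by Ol'shanskii [15], and no description of them is known.

**Lattice-ordered groups (ℓ-groups).** Pierce [16] proved that the variety of abelian ℓ-groups has AP and that the variety of all ℓ-groups does not. Gurchenkov proved that a variety with AP must be representable (see [7, §6]). AP also fails for large families of representable varieties, including the variety of all representable ℓ-groups; see Glass, Saracino and Wood [9] and Powell and Tsinakis [17]. In their survey, Fussner and Santschi [7, §6] ask whether any non-abelian variety of ℓ-groups has AP, and call this a long-standing mystery.

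### New results

We settle both problems.

**Theorem A.** *A variety of groups has AP if and only if it is abelian or is the variety of all groups.*

**Theorem B.** *A variety of ℓ-groups has AP if and only if it is trivial or is the variety of abelian ℓ-groups.*

The previously open case of Theorem A follows from a result that does not require closure under quotients. Write [a, Q] for the subgroup generated by the commutators [a, q] with q ∈ Q.

**Theorem C.** *Let 𝒦 be a class of groups that has AP and is closed under isomorphisms, subgroups and finite direct products. Suppose that some Q ∈ 𝒦 has an element a ≠ 1 with a ∈ [a, Q]. Then 𝒦 satisfies no group law.*

Section 5 shows that Theorem A does not extend to quasivarieties.

### Method

Janelidze [11] defines a *weak representation of actions* on an object X to be an object M of the same category, together with a natural injection SplExt(−, X) → hom(−, M). Thus one object of the category receives all actions on X. We use this to impose the laws of a variety on words that mix actions coming from different extensions.

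In Section 2, AP produces such an object inside Aut(X). In both theorems this excludes all laws once the variety has a non-abelian nilpotent member. For the remaining varieties of groups we assemble partial actions in a single group, one letter of a word at a time, and follow one element under conjugation.

The link between representability of actions and amalgamation is due to Borceux, Janelidze and Kelly [3] and, for weak representations, to Gray [10]. The use of transvections goes back to an example of B. H. Neumann (see [8, §2]). The induction in Section 3 adapts Abért's proof [1] that separating permutation groups satisfy no law. Lemma 4.1 is in the spirit of results that derive congruence extension from amalgamation, such as [12].

### Conventions

We write x^g = g⁻¹xg and [x, g] = x⁻¹x^g. Automorphisms act on the right. A *group law* of a class is a non-trivial element of a free group that vanishes identically on every member. A variety of groups with no group law is the variety of all groups. By induction, AP allows us to amalgamate finitely many algebras over a common subalgebra.

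## 2. Amalgamation gives a weak representation

Let 𝒱 be a variety of groups or of ℓ-groups, and let X ∈ 𝒱. Call σ ∈ Aut(X) *acting* if there are A ∈ 𝒱, an embedding i : X → A and an element g ∈ A such that

i(xσ) = i(x)^g for all x ∈ X.

Let M(X) be the set of acting automorphisms.

**Proposition 2.1.** *If 𝒱 has AP, then M(X) is a normal subgroup of Aut(X) and satisfies every group law of 𝒱.*

*Proof.* Let σ₁, …, σ_k ∈ M(X). Amalgamate their witnesses over X to obtain D ∈ 𝒱 containing X. Conjugation defines a homomorphism from the normalizer N_D(X) to Aut(X). Its image contains every σ_i, is contained in M(X), and satisfies the group laws of 𝒱. Hence M(X) is a subgroup satisfying these laws.

If (i, g) witnesses σ and α ∈ Aut(X), then the embedding x ↦ i(xα⁻¹) and the same element g witness α⁻¹σα. ∎

For a variety of groups this says that M(X) ∈ 𝒱. A split extension X ⋊ B in 𝒱 is determined up to isomorphism by its action, which is a homomorphism B → M(X). So M(X) is a weak representation of actions on X in Janelidze's sense.

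It matters that this representation lies in Aut(X). The variety of nilpotent groups of class at most 2 has weak representations [5], but by the next proposition it does not have AP. The proposition is covered by the known results above; we include a short proof.

**Proposition 2.2.** *Let 𝒱 be a variety of groups with AP that contains a non-abelian nilpotent group of class 2. Then 𝒱 is the variety of all groups.*

*Proof.* Take G = ⟨a, b⟩ ∈ 𝒱 with c = [b, a] central and non-trivial. After factoring out a subgroup of prime index in ⟨c⟩, we may assume that c has prime order p. Then b^p is central.

Let ⟨u⟩ be a cyclic group of the same order as b, and put

E = (G × ⟨u⟩)/⟨(b^p, u^p)⟩ ∈ 𝒱.

The natural map G → E is injective. The image b′ of (b, u) satisfies (b′)^p = 1 and (b′)^a = b′c. Since c is central and b′ is not, ⟨b′, c⟩ ≅ C_p × C_p.

Thus, for each n ≥ 2, the element a induces a transvection on the subgroup

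X = ⟨b′, c⟩ × C_p^{n−2} ≅ 𝔽_p^n

of E × C_p^{n−2}. All transvections are conjugate in GL_n(𝔽_p), and they generate SL_n(𝔽_p). By Proposition 2.1, SL_n(𝔽_p) ∈ 𝒱 for all n. So 𝒱 contains every finite group. Free groups are residually finite, so 𝒱 has no group law. ∎

## 3. Groups

Let 𝒦, Q and a be as in Theorem C. Define m ≥ 0 by ⟨a⟩ ≅ ℤ/mℤ. When a has infinite order, m = 0 and the conditions "c^m = 1" below are vacuous. Put

P = Q × Q, d = (a, a), e = (a, 1).

We use three properties of these elements.

* **(P1)** ⟨e, d⟩ = ⟨e⟩ × ⟨d⟩, and both factors are isomorphic to ℤ/mℤ.
* **(P2)** e lies in the normal closure of d in P.
* **(P3)** d is not central in P.

Property (P1) is clear. Property (P2) holds because [d, (q, 1)] = ([a, q], 1) and a ∈ [a, Q]. Property (P3) holds because [a, Q] ≠ 1.

The main step is to move an element by conjugation while fixing a given subgroup pointwise.

**Lemma 3.1.** *Let G ∈ 𝒦, let Y ≤ G, and let h, c ∈ G satisfy*

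c^m = 1, [c, Y] = 1, [c, h] ≠ 1.

*Then there are a group D ∈ 𝒦 containing G and elements t, c′ ∈ D such that*

[t, Y] = 1, (c′)^m = 1, [c′, G] = 1, [c′, h^t] ≠ 1.

*Proof.* Consider the following members of 𝒦:

A = G × ⟨e⟩ × ⟨d⟩, B = Y × P, H = Y × ⟨e⟩ × ⟨d⟩.

By (P1), H is a subgroup of B. Define f : H → A by

f(y, e^i, d^j) = (yc^i, e^i, d^j).

This map is well defined because c^m = 1. It is a homomorphism because c centralizes Y, and it is injective.

By AP there are D ∈ 𝒦 and embeddings u : A → D and v : B → D with u∘f = v on H. Identify G with u(G). Then:

1. v(Y) = Y, so v(P) centralizes Y.
2. v(d) = u(d), and this element centralizes G.
3. v(e) = c·u(e), and u(e) centralizes G.

By (3), v(e) does not commute with h. By (P2), v(e) is a product of conjugates of v(d)^{±1} by elements of v(P). Hence there is s ∈ v(P) such that v(d)^s does not commute with h.

Put t = s⁻¹ and c′ = v(d). Then [c′, h^t] ≠ 1 and (c′)^m = 1. The other two assertions are (1) and (2). ∎

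**Proof of Theorem C.** Let w = z₁z₂⋯z_n, with n ≥ 1, be a reduced word in a free group F. Each z_i is a basis element or the inverse of one. We prove the following by induction on j = 0, …, n.

> There are G ∈ 𝒦, a homomorphism ρ : F → G and elements h₀, …, h_j, c ∈ G such that:
>
> (i) h_i = h_{i−1}^{ρ(z_i)} for 1 ≤ i ≤ j;
>
> (ii) c^m = 1, and c commutes with h₀, …, h_{j−1} but not with h_j.

For j = 0, take G = P, c = d and ρ trivial. By (P3) we can choose h₀ not commuting with d.

Suppose the statement holds for some j < n. Apply Lemma 3.1 with Y = ⟨h₀, …, h_{j−1}⟩ and h = h_j, obtaining D, t and c′. Put z = z_{j+1} and g = ρ(z) ∈ G. Define ρ′ : F → D by ρ′(z) = tg, and by ρ′ = ρ on all basis elements other than z^{±1}.

We check that the equations (i) with i ≤ j remain true for ρ′.

* If z_i ≠ z^{±1}, nothing has changed.
* If z_i = z, then h_{i−1} ∈ Y, so h_{i−1}^{tg} = h_{i−1}^g = h_i.
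* If z_i = z⁻¹, then i ≠ j because w is reduced. Hence h_i ∈ Y, and h_{i−1}^{g⁻¹t⁻¹} = h_i^{t⁻¹} = h_i.

Put h_{j+1} = h_j^{tg}, so that (i) holds for j + 1. The element c′ centralizes G, so it commutes with h₀, …, h_j and with g. Therefore

[c′, h_{j+1}] = [c′, h_j^t]^g ≠ 1.

This gives (ii) and completes the induction.

For j = n, the element c commutes with h₀ but not with h_n = h₀^{ρ(w)}. Hence ρ(w) ≠ 1, and w is not a law of 𝒦. ∎

**Proof of Theorem A.** Sufficiency was recalled in the introduction. Conversely, let 𝒱 be a non-abelian variety with AP. Choose Q = ⟨x, y⟩ ∈ 𝒱 with a = [x, y] ≠ 1.

The subgroup [a, Q] is normal, since [a, g]^h = [a, h]⁻¹[a, gh]. In Q/[a, Q] the commutator of the two generators is central, so this quotient is nilpotent of class at most 2.

If the quotient is non-abelian, Proposition 2.2 applies. If it is abelian, then a ∈ [a, Q] and Theorem C applies. In both cases 𝒱 is the variety of all groups. ∎

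## 4. Lattice-ordered groups

An *o-group* is a totally ordered group. An ℓ-group is *representable* if it is a subdirect product of o-groups, and a variety is representable if all its members are. Elements x and y are *disjoint* if x ∧ y = 1. Put |g| = g ∨ g⁻¹. For x, y ≥ 1, write x ≪ y if x^n < y for all n ≥ 1. For z ≥ 1, the convex ℓ-subgroup of G generated by z is

G(z) = {g ∈ G : |g| ≤ z^n for some n ≥ 1}.

We use the following standard facts; see [4].

* **(F1)** Every g can be written as g₁g₂⁻¹ with 1 ≤ g₁, g₂ ≤ |g|, and |g| ≤ |g²|. If z₁, z₂ ≥ 1 and 1 ≤ g ≤ z₁z₂, then g = h₁h₂ with 1 ≤ h_i ≤ z_i (Riesz decomposition).
* **(F2)** Disjoint elements commute. An element disjoint from y and y′ is disjoint from yy′. Pairwise commuting elements generate an abelian ℓ-subgroup. Any n pairwise disjoint elements greater than 1 generate ℤ^n with the coordinatewise order.
* **(F3)** An ℓ-group is representable if and only if no element greater than 1 is disjoint from one of its conjugates. In a representable ℓ-group, x ∧ y = 1 implies x ∧ y^t = 1, and x² = y² implies x = y.
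* **(F4)** Let G be an o-group and c > 1. Then G₋(c) = {g : |g| ≪ c} is a convex subgroup, normal in G(c). The quotient G(c)/G₋(c) embeds as an ordered group in ℝ (Hölder). Every order automorphism of a subgroup of ℝ is multiplication by a positive real number.

All ultraproducts are taken over a fixed non-principal ultrafilter on the positive integers. An ultraproduct of o-groups in a variety 𝒱 is an o-group in 𝒱.

### 4.1. Reduction to the nilpotent case

**Lemma 4.1.** *Let 𝒱 be a variety of ℓ-groups with AP. Let H be an ℓ-subgroup of A ∈ 𝒱, and let φ : H → Q be a surjective ℓ-homomorphism. Let x, y ∈ H and t ∈ A satisfy x ≥ 1 and y = x^t. Assume that either*

(a) *𝒱 is representable, or*

(b) *|t| ≤ z for some z ∈ H.*

*Then φ(x) = 1 implies φ(y) = 1.*

*Proof.* Embed H in H × Q by h ↦ (h, φ(h)), and amalgamate A and H × Q over H in some D ∈ 𝒱. In D, the element x is identified with (x, 1), and y with (y, φ(y)).

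Put q = (1, φ(y)). Then 1 ≤ q ≤ y and q ∧ x = 1. It suffices to show that q ∧ y = 1. In case (a) this follows from (F3).

In case (b), replace z by z ∨ x. In D we have z = z₁z₂, where z₁ = (z, 1) and z₂ = (1, φ(z)) are disjoint. By (F1), t lies in the subgroup generated by the order intervals [1, z₁] and [1, z₂]. The first interval lies in D(z₁). By (F2), the second centralizes D(z₁). So t normalizes D(z₁).

Since 1 ≤ x ≤ z₁, it follows that y ∈ D(z₁). As q is disjoint from z₁, it is disjoint from y. ∎

The next lemma is Gurchenkov's theorem. We give a short proof, by composing two partial actions.

**Lemma 4.2.** *A variety 𝒱 of ℓ-groups with AP is representable.*

*Proof.* Suppose not. By (F3) there are G ∈ 𝒱 and a, g ∈ G with a > 1 and a ∧ a^g = 1. In G × G, the elements

p₁ = (a, 1), p₂ = (1, a), q₁ = (a^g, 1), q₂ = (1, a^g)

generate an ℓ-subgroup X ≅ ℤ⁴. Conjugation by (g, g) sends p₁ to q₁ and p₂ to q₂.

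Every permutation of these four generators extends to an automorphism of X. So there is a second embedding of X in G × G, under which conjugation by (g, g) sends q₁ to p₂ and q₂ to p₁. Amalgamate the two embeddings. The product t of the two conjugating elements interchanges p₁ and p₂.

The ℓ-subgroup H generated by p₁, p₂ and t² is abelian. The quotient map H → H/H(p₁) kills p₁ but not p₂ = p₁^t. Since |t| ≤ |t²| ∈ H, this contradicts Lemma 4.1(b). ∎

**Lemma 4.3.** *A non-abelian variety 𝒱 of ℓ-groups with AP contains an o-group K with elements a, b, c such that c is central, 1 < c ≪ b and b^a = bc.*

*Proof.* By Lemma 4.2, 𝒱 is representable. We first observe:

(∗) No o-group A ∈ 𝒱 has elements x, t with 1 < x ≪ x^t.

Otherwise, with y = x^t, the quotient map A(y) → A(y)/A₋(y) would kill x but not y, contrary to Lemma 4.1(a). It follows from (∗) that every convex subgroup of an o-group in 𝒱 is normal.

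Since 𝒱 is representable and non-abelian, it contains an o-group G with elements a, b such that c = [b, a] ≠ 1. Put K = G/G₋(|c|), and keep the same names for the images of a, b and c. Then c ≠ 1 in K. The convex subgroup C = K(|c|) is normal and, by (F4), embeds in ℝ.

Each g ∈ K acts on C as multiplication by some λ > 0. Suppose λ ≠ 1. Replacing g by g⁻¹ if necessary, assume λ > 1. In the ultrapower of K, the class t of the sequence (g^ν)_{ν≥1} then satisfies |c| ≪ |c|^t, contrary to (∗). Hence C is central.

Because c is central, inverting either a or b inverts c = [b, a]. So we may arrange that b > 1, and then that c > 1. Finally, b is not central, so b ∉ C, which means that c ≪ b. ∎

### 4.2. The weak representation excludes all laws

**Proposition 4.4.** *A non-abelian variety 𝒱 of ℓ-groups with AP satisfies no group law.*

*Proof.* Take K, a, b and c from Lemma 4.3, and let L be the ultrapower of K. For g ∈ {a, b, c} and k ≥ 0, let g_k ∈ L be the class of the sequence (g^{ν^k})_{ν≥1}. The c_k are central, the b_k commute with each other, and

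b_i^{a_k} = b_i c_{i+k}.

Moreover,

1 < c₀ ≪ c₁ ≪ ⋯, b₀ ≪ b₁ ≪ ⋯, and c_k ≪ b₀ for all k.

Fix r ≥ 1 and put n = 2^r. Let X = ℤ^n, written additively and ordered lexicographically, with basis e₁ ≫ e₂ ≫ ⋯ ≫ e_n > 0. As an abelian ℓ-group it belongs to 𝒱, since it embeds in L as shown below.

For 0 ≤ m ≤ k with m + k ≤ n, define an order automorphism σ_{m,k} of X by

e_i ↦ e_i + e_{i+k} for i ≤ m, e_i ↦ e_i for i > m.

We claim that σ_{m,k} ∈ M(X). Map X to L by

e_i ↦ b_{m−i} for i ≤ m, e_i ↦ c_{n−i} for i > m.

The images commute and form a ≪-decreasing sequence of elements greater than 1, so this is an embedding of o-groups. Conjugation by a_{n−m−k} fixes every c_j. For i ≤ m it sends b_{m−i} to b_{m−i}c_{n−i−k}, which is the image of e_i + e_{i+k} because m < i + k ≤ n. This proves the claim.

By Proposition 2.1, M(X) is a group. So for 1 ≤ m ≤ n/2 it contains

τ_m = σ_{m,m} σ_{m−1,m}⁻¹.

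This automorphism sends e_m to e_m + e_{2m} and fixes the other basis vectors. Hence τ₁, τ₂, τ₄, …, τ_{n/2} generate the unitriangular group UT_{r+1}(ℤ), acting on the span of e₁, e₂, e₄, …, e_n.

By Proposition 2.1 again, a group law of 𝒱 would hold in UT_{r+1}(ℤ) for every r. It would then hold in every UT_{r+1}(𝔽₂), and so in every finite 2-group. This is impossible, because free groups are residually finite 2-groups. ∎

### 4.3. Free subgroups obstruct amalgamation

**Proposition 4.5.** *A representable variety 𝒱 of ℓ-groups that satisfies no group law does not have AP.*

*Proof.* Let F be the free group on a and t.

*Step 1: F has a total order making it a member of 𝒱.* Enumerate F∖{1} as w₁, w₂, …. Two non-trivial normal subgroups of F intersect non-trivially, since otherwise F would contain ℤ². So for each ν there is an element r_ν ≠ 1 lying in the normal closure of each of w₁, …, w_ν.

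The word r_ν is not a law of 𝒱, and 𝒱 is representable. Hence some homomorphism from F to an o-group G_ν ∈ 𝒱 does not kill r_ν. It therefore kills none of w₁, …, w_ν. These homomorphisms embed F in the ultraproduct of the G_ν. Give F the induced order.

*Step 2: adjoining an infinitesimal.* A least element greater than 1 in F would be central, so there is none. This has two consequences. First, as F is countable, there is a sequence of elements ε_ν > 1 that is eventually below each given g > 1. Second, for each g > 1 there is h > 1 with h² ≤ g: choose 1 < s < g and take h = min(s, s⁻¹g).

In the ultrapower of F, put

I = {x : |x| < g for all g ∈ F with g > 1}.

By the second consequence, I is a subgroup. It is normalized by F and meets F trivially. It contains the class ε ≠ 1 of the sequence (ε_ν). Thus B = FI is an o-group in 𝒱, and there is a group retraction π : B → F with kernel I. By the definition of I, π(x) > 1 implies x > 1.

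*Step 3: two embeddings with no amalgam.* The subgroup H = ⟨a, a^t, t²⟩ has index 2 in F and is free on these three generators. Define a group homomorphism f : H → B by

f(a) = a, f(t²) = t², f(a^t) = a^t ε.

Then π∘f is the inclusion of H in F. Hence f is injective and order-preserving, so it is an embedding of ℓ-groups.

Suppose that u : F → D and v : B → D are embeddings with D ∈ 𝒱 and u = v∘f on H. Then u(a) = v(a) and u(t)² = v(t)². By (F3), u(t) = v(t). Therefore

v(a^t) = u(a^t) = v(a^t ε),

which gives ε = 1, a contradiction. ∎

**Proof of Theorem B.** A non-abelian variety with AP would be representable by Lemma 4.2 and would satisfy no group law by Proposition 4.4. This contradicts Proposition 4.5.

By Weinberg's theorem, the only varieties consisting of abelian ℓ-groups are the trivial variety and the variety of all abelian ℓ-groups (see [4]). The first clearly has AP, and the second has AP by Pierce [16]. ∎

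## 5. Theorem A does not extend to quasivarieties

The following example also shows that the hypothesis on Q in Theorem C cannot be weakened to "Q is non-abelian".

**Proposition 5.1.** *The quasivariety 𝒬 defined by x⁴ = 1 and (x² = 1 ⇒ [x, y] = 1) contains the quaternion group and has AP.*

*Proof.* The first assertion is clear. For the second, recall that if V and W are 𝔽₂-vector spaces, then central extensions with kernel W and quotient V are classified by their squaring maps V → W, and every quadratic map occurs. Consequently, a pair of linear maps compatible with the squaring maps of two such extensions is induced by a homomorphism between them.

For G ∈ 𝒬, put W_G = {x : x² = 1} and V_G = G/W_G. Then G is such an extension, and its squaring map q_G vanishes only at 0.

Let H be a common subgroup of A, B ∈ 𝒬. Write V_A = V_H ⊕ A₀ and V_B = V_H ⊕ B₀. Let W₀ be the vector space pushout of W_A and W_B over W_H. Put

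V = V_H ⊕ A₀ ⊕ B₀, W = W₀ ⊕ (A₀ ⊗ B₀),

and define a quadratic map q : V → W by

q(h + a + b) = q_A(h + a) + q_B(h + b) + q_H(h) + a ⊗ b.

It extends q_A and q_B. It vanishes only at 0, because a ⊗ b ≠ 0 unless a = 0 or b = 0. So the corresponding central extension D lies in 𝒬.

The inclusions of vector spaces are induced by embeddings u : A → D and v : B → D. On H, these differ by a linear map δ : V_H → W. Extend δ linearly to V_B, and replace v by the embedding b ↦ v(b)δ(bW_B). The two embeddings now agree on H. ∎
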